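\documentclass[reqno]{amsart}
\usepackage{amssymb,esint,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\D}{div}
\def\TT{\mathbb T}
\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\ep{\varepsilon}
\def\p{\partial}
\def\CC{\mathcal C}
\numberwithin{equation}{section}

\begin{document}

\title{Polynomial cost and unattainable states for the transport equation with Sobolev velocity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask which rearrangements can be produced by a divergence-free velocity field in $L^1_tW^{1,p}$, $p>1$, in dimensions $d\ge2$. By the Crippa--De Lellis estimate, distorting distances by a factor $L$ on a set of fixed measure costs at least of order $\log L$. We prove that this estimate has no converse. There are smooth volume-preserving diffeomorphisms of distortion $L$ that cost at least $cL^{1/3}$. There is also a volume-preserving homeomorphism that satisfies the Crippa--De Lellis bounds for all finite $p$ and is not the flow map of any such field. Both statements hold already for a single transported scalar. They come from a new directional estimate: a Sobolev flow can strongly amplify small oscillations in only a few directions.
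\end{abstract}

\maketitle

\section{Introduction}

A density $\rho$ carried by an incompressible velocity field $u$ on the torus $\TT^d$, $d\ge2$, obeys the transport equation
\begin{equation}\label{eq:transport}
\begin{cases}
\p_t\rho+u\cdot\nabla\rho=0,\qquad \D u=0,\\
\rho|_{t=0}=\rho_0 .
\end{cases}
\end{equation}
Suppose that $u\in L^1(0,1;W^{1,p}(\TT^d))$. By the theory of DiPerna and Lions \cite{DL}, $u$ has a unique measure-preserving flow $X_t$, and the only bounded weak solution of \eqref{eq:transport} is given by $\rho(t,X_t(x))=\rho_0(x)$. We say that $u$ \emph{transports $\rho_0$ to $\rho_1$} if $\rho_1\circ X_1=\rho_0$ almost everywhere. The \emph{cost} of $u$ is
\[
\CC_p(u)=\int_0^1\|\nabla u(t)\|_{L^p}\,dt .
\]
If the enstrophy is held equal to one, then $\CC_2$ is the duration of the motion.

The basic restriction on the maps $X_1$ is the following.

\begin{theorem}[Crippa--De Lellis \cite{CDL}]\label{thm:CDL}
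Let $p>1$. There is $g\ge0$ with $\|g\|_{L^p}\le C_{d,p}\,\CC_p(u)$ such that, for $x,y$ outside a null set,
\begin{equation}\label{eq:CDL}
e^{-g(x)-g(y)}|x-y|\le|X_1(x)-X_1(y)|\le e^{g(x)+g(y)}|x-y| .
\end{equation}
\end{theorem}

This estimate is saturated by examples, and its linearization characterizes the space $W^{1,p}$. It is therefore natural to ask whether it is the only restriction. Let $\mathcal D$ be the group of time-one maps of smooth, time-dependent, divergence-free fields on $\TT^d$.

\begin{question}\label{q}
Let $p>1$.
\begin{enumerate}
\item Can every $L$-bi-Lipschitz map in $\mathcal D$ be realized as $X_1$ at cost $O(1+\log L)$?
\item Is every volume-preserving homeomorphism that satisfies \eqref{eq:CDL} with $g\in L^p$ the flow map of a divergence-free field in $L^1_tW^{1,p}$?
\end{enumerate}
\end{question}

Both answers are negative, and the first fails by an exponential margin.

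\begin{theorem}\label{thm:short}
Let $d\ge2$.
\begin{enumerate}
\item For every large $L$ there is an $L$-bi-Lipschitz map $\Phi\in\mathcal D$ such that, for every $p>1$, every divergence-free field with $X_1=\Phi$ satisfies $\CC_p(u)\ge c_{d,p}L^{1/3}$.
\item There is a volume-preserving homeomorphism of $\TT^d$ that satisfies \eqref{eq:CDL} with $g\in\bigcap_{q<\infty}L^q$ and is not the flow map of any divergence-free field in $L^1_tW^{1,p}$, for any $p>1$.
\end{enumerate}
\end{theorem}

\subsection{Background and main results}

Unbounded weak solutions of \eqref{eq:transport} need not follow the flow. This was discovered by Modena and Sz\'ekelyhidi \cite{MSz}; see also \cite{MSa,BCD}. Using intermittency in time, Cheskidov and Luo \cite{CL} showed that for $d\ge3$, $r>1$ and $\frac1p+\frac1r>1$, every smooth time-periodic density with constant mean is an $L^1_tL^r$ limit of weak solutions driven by fields in $L^1_tW^{1,p}$. They conjectured that uniqueness in $L^\infty_tL^r$ fails in the same range. That problem was recently decided in the other direction. Colombo and Sorella \cite{CS} and Huysmans \cite{Hu} proved uniqueness in $L^\infty_tL^r$ when $\frac1p+\frac{d-1}{dr}\le1$ and $(p,r)\ne(d,1)$, which matches the counterexamples of Bru\`e, Colombo and Kumar \cite{BCK}.

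The border between flexibility and rigidity is thus known. Our subject is the rigid side, where one would like to know which states can be reached and at what cost. Equimeasurability is necessary, and \cite{EIB} discusses the difficulty of exact reachability. The quantitative restrictions that we know of are all logarithmic:
\begin{enumerate}
\item the estimate \eqref{eq:CDL}, in which $g(y)$ can be dropped when $p>d$ \cite{CC};
\item exponential lower bounds on mixing scales \cite{CDL,Se,IKX};
\item the propagation of a logarithm of a derivative \cite{Le,BN,MeS}.
\end{enumerate}
These are sharp in the sense that some flows attain them \cite{ACM,YZ,BN}. Moreover, Yao and Zlato\v s \cite{YZ} unmixed general sets approximately, at a cost that is logarithmic in their scale. Our main theorem shows that the cost of exact transport behaves differently, starting from any nonconstant smooth density.

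\begin{theorem}\label{thm:poly}
Let $d\ge2$ and let $\bar\rho\in C^\infty(\TT^d)$ be nonconstant. For every $L\ge L_0(\bar\rho)$ there is $\Phi\in\mathcal D$ with
\[
\|D\Phi\|_\infty\le L,\qquad\|D\Phi^{-1}\|_\infty\le L
\]
and the following property. If $1<p\le\infty$ and a divergence-free field $u\in L^1_tW^{1,p}$ transports $\bar\rho\circ\Phi$ to $\bar\rho$, or $\bar\rho$ to $\bar\rho\circ\Phi$, then
\[
\CC_p(u)\ge c\,L^{1/3},\qquad c=c(\bar\rho,p)>0 .
\]
\end{theorem}

For a homeomorphism $\Phi$, define the pointwise distortion
\[
\mathcal L_\Phi(x)=\sup_{y\ne x}\max\Big\{\frac{|\Phi(x)-\Phi(y)|}{|x-y|},\ \frac{|x-y|}{|\Phi(x)-\Phi(y)|}\Big\}.
\]
Then \eqref{eq:CDL} holds for $\Phi$ with $g=\log\mathcal L_\Phi$, even without the term $g(y)$.

\begin{theorem}\label{thm:unreach}
Let $d\ge2$ and let $\bar\rho\in C^\infty(\TT^d)$ be nonconstant. There is a volume-preserving homeomorphism $\Phi$ of $\TT^d$ with the following properties.
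\begin{enumerate}
\item $\Phi$ and $\Phi^{-1}$ are log-Lipschitz, and each is smooth outside one point.
\item $\int\mathcal L_\Phi^{\,s}\,dx<\infty$ for every $0<s<1/3$.
\item For no $p>1$ does a divergence-free field in $L^1_tW^{1,p}$ transport $\bar\rho\circ\Phi$ to a $C^2$ function, or a $C^2$ function to $\bar\rho\circ\Phi$.
\item There is a smooth, strictly increasing function $\beta$ such that $\beta\circ\bar\rho\circ\Phi$ is $C^\infty$. No field as in (3) transports it to $\beta\circ\bar\rho$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:short}]
Take $\bar\rho=\sin2\pi x_1$. A field with $X_1=\Phi$ transports $\bar\rho\circ\Phi$ to $\bar\rho$. So part (1) follows from Theorem \ref{thm:poly}, and part (2) follows from Theorem \ref{thm:unreach} with $g=\log\mathcal L_\Phi$.
\end{proof}

\begin{remark}
We comment on the scope of these results.
\begin{enumerate}
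\item They are lower bounds. We do not characterize the flow maps, and we do not know whether the exponent $1/3$ is optimal. The case $p=1$ is not covered.
\item They concern exact transport. The relevant oscillations occur at extremely small scales, so there is no conflict with approximate unmixing.
\item Winding numbers give strong lower bounds for continuous isotopies \cite{ER}, and for factorizations of planar maps into maps of small distortion \cite{FH}; see \cite{DRS} for factorization on large sets. Sobolev flows need not be continuous \cite{ACM}, and our obstruction is not topological. In Theorem \ref{thm:short}(1), the map can be taken uniformly as close to the identity as we like.
\end{enumerate}
\end{remark}

\subsection{Amplification and its limits}

This subsection and the next are informal. Conjugation by $\operatorname{diag}(\lambda,\lambda^{-1})$ multiplies the slope of a horizontal shear by $\lambda^2$, at an extra cost of order $\log\lambda$. This is why large distortion can be cheap. The gain, however, is available only to oscillations whose frequency lies within an angle $\lambda^{-2}$ of one direction.

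Consider a small ball carried by a flow of cost $G$. Its deformation is a path of length about $G$ in the special linear group. As a function of the direction, the gain at each time is a Poisson kernel, and so it has bounded integral. It follows that, out of $m\gg G$ equally spaced directions, only $O(G)$ are ever amplified by a factor $m$. In the remaining directions the gain is bounded on average.

Now let $\rho_0$ oscillate in all $m$ directions, at $n$ well separated scales, with relative amplitude $b/\sqrt n$. Since $\nabla u$ has a square function in $L^p$, at one of these scales $u$ has relative amplitude only $G/\sqrt n$. For large $n$ the problem linearizes there, and we find $G\gtrsim\min\{m,b\}$.

Choosing a quiet scale by a square function is a form of quantitative differentiation \cite{Do}. For other uses of such ideas in transport, see \cite{MeS,BCDJ}.

\subsection{A confined random walk of gradients}

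Take $b=m$. Composing the $n$ oscillations makes the gradient perform a random walk in $SL_2$ with total variance $m^3$. Left alone, this walk would grow exponentially in $m^3$. We return it to the identity after each unit of variance, using four sawtooth shears of maximal slope about $L$. Each return fails on a set of measure about $1/L$, and on that set we stop. Hence $L\sim m^3$ suffices, which gives the exponent $1/3$.

The gradients are laminates with a volume constraint, as in \cite{MSv}. The device of sending a small mass far away is familiar from the staircase laminates of \cite{CFM}.

\subsection{Organization of the paper}
\begin{itemize}
\item Section \ref{sec:pre} fixes notation and records two standard tools.
\item Section \ref{sec:main} states the two main propositions and deduces Theorems \ref{thm:poly} and \ref{thm:unreach}.
\item Section \ref{sec:dir} studies the directions amplified by a linear flow.
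\item Sections \ref{sec:scale} and \ref{sec:lin} prove the lower bound, Proposition \ref{prop:lower}.
\item Sections \ref{sec:walk} and \ref{sec:real} give the construction, Proposition \ref{prop:build}.
\end{itemize}

\section{Preliminaries}\label{sec:pre}

\subsection{Notations}
\begin{itemize}
\item $\TT^d=\RR^d/\ZZ^d$, and $|x-y|$ is the distance on the torus. Matrices carry the operator norm. $B_R$ is the ball of radius $R$ about $0$ in $\RR^d$.
\item We write $x=(x',x'')$ with $x'=(x_1,x_2)$, and we identify $\RR^2$ with $\Pi=\RR^2\times\{0\}$. We put $z^\perp=(-z_2,z_1,0,\dots,0)$ and $\nabla^\perp=(-\p_2,\p_1,0,\dots,0)$.
\item A cube $Q$ is closed, has side at most $1/4$, and is identified with a cube in $\RR^d$. Its concentric dilates are denoted by $\lambda Q$.
\item We fix an even function $\eta\ge0$ in $C_c^\infty(B_1)$ with integral one. We put $\eta_\lambda=\lambda^{-d}\eta(\cdot/\lambda)$, and $f_\lambda=f*\eta_\lambda$ in space.
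\item For a positive integer $m$ and $1\le j\le m$, we put $s_j=1+j/m$ and $\zeta_j=e_1+s_je_2$.
\item Constants in $\lesssim$ and $O(\cdot)$ depend only on $d$, unless stated otherwise.
\end{itemize}
From \cite{DL} we use that $X_t$ preserves measure, that almost every trajectory is an absolutely continuous solution of $\dot X=u(t,X)$, and that $-u(1-t)$ has time-one map $X_1^{-1}$. By the last fact, it suffices to prove our theorems in one time direction. Since $\CC_p$ increases with $p$, we may assume $1<p\le2$.

\subsection{A square function estimate}

\begin{lemma}\label{lem:square}
For $1<p\le2$ there is $K_p=K_p(d)\ge1$ with the following property. If the intervals $[\lambda_k,\lambda_k']\subset(0,\infty)$, $1\le k\le n$, have disjoint interiors, then
\[
\sum_{k=1}^n\|f_{\lambda_k}-f_{\lambda_k'}\|_{L^1(\TT^d)}\le K_p\sqrt n\,\|f\|_{L^p(\TT^d)} .
\]
\end{lemma}

\begin{proof}
The function $\psi(\xi)=\xi\cdot\nabla\hat\eta(\xi)$ is Schwartz and vanishes at $0$. For any choice of signs, the symbol $\sum_k\pm\int_{\lambda_k}^{\lambda_k'}\psi(\lambda\xi)\,d\lambda/\lambda$ therefore satisfies the Mikhlin conditions with uniform constants. The multiplier theorem, transference to the torus and Khintchine's inequality \cite{Gr} give
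\[
\Big\|\Big(\sum_k|f_{\lambda_k}-f_{\lambda_k'}|^2\Big)^{1/2}\Big\|_{L^p}\le K_p\|f\|_{L^p}.
\]
The claim follows from the Cauchy--Schwarz inequality in $k$.
\end{proof}

\subsection{Straightening the density}

\begin{lemma}\label{lem:straight}
Let $\bar\rho\in C^\infty(\TT^d)$ satisfy $\bar\rho(0)=0$ and $\p_1\bar\rho(0)=1$. There are $\Psi\in\mathcal D$ and a cube $Q=[-\varrho,\varrho]^d$ such that $\bar\rho\circ\Psi=x_1$ on $Q$.
\end{lemma}

\begin{proof}
Near $0$, put $f_t=(1-t)x_1+t\bar\rho$ for $0\le t\le1$. Since $\p_1f_t(0)=1$, the problem
\[
\nabla^\perp H_t\cdot\nabla f_t=x_1-\bar\rho,\qquad H_t|_{\{x_2=0\}}=0,
\]
is noncharacteristic. It has a smooth solution in a neighborhood of $0$ that is independent of $t$. The right side vanishes at $0$, so $\nabla^\perp H_t(0)=0$. Cut $H_t$ off, and let $\Psi_t$ be the flow of $\nabla^\perp H_t$. This flow fixes $0$, and $f_t\circ\Psi_t$ is independent of $t$ near $0$. Take $\Psi=\Psi_1$.
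\end{proof}

\section{The main propositions and proof of Theorems \ref{thm:poly} and \ref{thm:unreach}}\label{sec:main}

\subsection{Corrugated densities}

\begin{definition}\label{def:corr}
A function $f$ has an \emph{$(m,a,\ep)$-corrugation at $(x,r)$} if there are $c\in\RR$, a vector $\ell\in\Pi$ with $|\ell|\le2$, amplitudes $a_j\in[a,5a]$ and phases $\vartheta_j$ such that
\begin{equation}\label{eq:corr}
\Big|\frac{f(x+ry)}r-c-\ell\cdot y-\sum_{j=1}^ma_j\cos(2\pi\zeta_j\cdot y+\vartheta_j)\Big|\le\ep a\qquad\text{for }|y|\le\frac1\ep .
\end{equation}
We say that $f$ is \emph{$(m,b,\ep,n,\mu)$-corrugated} if there are scales $r_1,\dots,r_n$ and sets $E_1,\dots,E_n\subset\TT^d$ such that, with $r_0=1$,
\[
0<r_k\le n^{-2}r_{k-1},\qquad|E_k|\ge\mu>0,
\]
and $f$ has an $(m,b/\sqrt n,\ep)$-corrugation at $(x,r_k)$ for every $x\in E_k$.
\end{definition}

The first proposition is the directional estimate. Its conclusion is linear in $m$ and $b$, with no logarithm.

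\begin{proposition}\label{prop:lower}
There is $c_0=c_0(d)>0$ with the following property. Given $m\ge2000$ and $b,M>0$, there are $\ep\in(0,1)$ and $N$ such that the following holds for all $n\ge N$, $\mu>0$ and $1<p\le2$.

Let $\rho_0\in L^\infty(\TT^d)$ be $(m,b,\ep,n,\mu)$-corrugated. If a divergence-free field $u\in L^1_tW^{1,p}$ transports $\rho_0$ to a function $\rho_1$ with $\|\rho_1\|_{C^2}\le M$, then
\[
\CC_p(u)\ge c_0K_p^{-1}\mu\min\{m,b\}.
\]
\end{proposition}

The second proposition produces such densities with a distortion that is independent of $n$.

\begin{proposition}\label{prop:build}
Given $m\ge1$ and $\ep\in(0,1)$, there is $N'$ such that the following holds for all $n\ge N'$, every cube $Q$ and every $\kappa>0$. There is $\phi\in\mathcal D$, equal to the identity outside $\frac34Q$, with
\[
\|D\phi\|_\infty+\|D\phi^{-1}\|_\infty\lesssim m^3,\qquad\|\phi-\id\|_\infty\le\kappa .
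\]
Moreover, every function that agrees on $Q$ with the first component $\phi^1$ is $(m,m,\ep,n,2^{-d-2}|Q|)$-corrugated.
\end{proposition}

\subsection{Proof of Theorem \ref{thm:poly}}

After a translation, a permutation of the coordinates and an affine change of the values of $\bar\rho$, Lemma \ref{lem:straight} applies. Fix $\Psi$ and $Q$ as in that lemma.

Let $m\ge2000$. Take $\ep$ and $N$ from Proposition \ref{prop:lower}, with $b=m$ and $M=\|\bar\rho\|_{C^2}$. Take $\phi$ from Proposition \ref{prop:build}, with $n\ge\max\{N,N'\}$. Then $\Phi=\Psi\circ\phi$ and its inverse have derivatives bounded by $C_\Psi m^3$, and $\bar\rho\circ\Phi=\phi^1$ on $Q$. So every field that transports $\bar\rho\circ\Phi$ to $\bar\rho$ satisfies
\[
\CC_p(u)\ge c_0K_p^{-1}2^{-d-2}|Q|\,m .
\]
It remains to let $m$ be the largest integer with $C_\Psi m^3\le L$. \qed

If $\bar\rho=x_1$ on $Q$ from the start, we may take $\Psi=\id$. Then $\Phi$ is within $\kappa$ of the identity.

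\subsection{Proof of Theorem \ref{thm:unreach}}

Keep $\Psi$ and $Q=[-\varrho,\varrho]^d$ as above. For large $j$, consider the disjoint cubes $Q_j=2^{-j}\varrho\,[3,4]^d\subset Q$, and put $m_j=j2^{dj}$. Let $\phi_j$ be given by Proposition \ref{prop:build} on $Q_j$, with
\[
m=m_j,\qquad\kappa=\min\{e^{-m_j^3},\,2^{-j-5}\varrho\},
\]
and with $\ep$ and $n$ suitable for Proposition \ref{prop:lower} when $b=m_j$ and $M=j$. Let $\phi$ equal $\phi_j$ on $Q_j$ and the identity elsewhere. This is a volume-preserving homeomorphism, smooth outside $0$. Put $\Phi=\Psi\circ\phi$ and $\rho_0=\bar\rho\circ\Phi$.

\emph{Parts (1) and (2).} If $x$ and $y$ do not lie in the same $Q_j$, then $\phi$ moves each of them by at most $|x-y|/4$. If both lie in $Q_j$, then their distance is distorted by a factor $\lesssim m_j^3$. Hence $\mathcal L_\phi\le2$ off the cubes and $\mathcal L_\phi\lesssim m_j^3$ on $Q_j$. Part (2) follows, because $\sum_j2^{-dj}m_j^{3s}<\infty$ for $s<1/3$.

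For $x,y\in Q_j$ at distance $h$, we have
\[
|\phi(x)-\phi(y)|\le\min\{Cm_j^3h,\ h+2e^{-m_j^3}\}\lesssim h\,(1+|\log h|).
\]
The same bound holds for $\phi^{-1}$. This proves (1).

\emph{Part (3).} Suppose that $u$ transports $\rho_0$ to $\rho_1\in C^2$. We have $\rho_0=\phi_j^1$ on $Q_j$. For all large $j\ge\|\rho_1\|_{C^2}$, Proposition \ref{prop:lower} gives
\[
\CC_p(u)\ge c_0K_p^{-1}2^{-d-2}|Q_j|\,m_j=c_0K_p^{-1}2^{-d-2}\varrho^d\,j .
\]
Letting $j\to\infty$, we reach a contradiction.

\emph{Part (4).} On $Q_j$, both $\rho_0$ and $x_1$ take values in $I_j=[0,2^{2-j}\varrho]$. We can choose a smooth, strictly increasing $\beta$ with $\beta(0)=0$ whose $C^j(I_j)$ norms are below any prescribed positive numbers. Indeed, let $\beta'$ be a sum of nonnegative bumps that is locally finite and positive on $\RR\setminus\{0\}$, with sufficiently small coefficients. In this way we arrange that
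\[
\|\beta\circ\rho_0-\beta\circ\bar\rho\circ\Psi\|_{C^j(Q_j)}\le2^{-j}.
\]
Then $\beta\circ\rho_0-\beta\circ\bar\rho\circ\Psi$ is a series of smooth functions, supported in the cubes $Q_j$, that converges in every $C^k$. So $\beta\circ\rho_0$ is smooth. Since $\beta$ is injective, a field that transports $\beta\circ\rho_0$ to $\beta\circ\bar\rho$ also transports $\rho_0$ to $\bar\rho$. This is excluded by (3). \qed

\section{Amplified directions}\label{sec:dir}

For an invertible $d\times d$ matrix $A$, put $B=A^{-T}$ and define the \emph{gain}
\[
P_A(s)=\frac{|Be_1\wedge Be_2|}{|B(e_1+se_2)|^2},\qquad s\in\RR .
\]
Completing the square in the denominator gives
\begin{equation}\label{eq:poisson}
P_A(s)=\frac{\tau}{(s-s_*)^2+\tau^2},\qquad s_*=-\frac{Be_1\cdot Be_2}{|Be_2|^2},\quad\tau=\frac{|Be_1\wedge Be_2|}{|Be_2|^2}.
\end{equation}
So $P_A$ is a Poisson kernel. It is unimodal, and its integral is $\pi$ for every $A$.

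\subsection{Wave packets}

For $R\ge1$ and $s\in[1,2]$, put
\[
\Theta_s(y)=\eta_R(y)\,e^{-2\pi i(y_1+sy_2)} .
\]
We will test against $\p_1^2\Theta_s$. This function annihilates affine functions, is supported in $B_R$, and is $O(R^{-d})$.

\begin{lemma}\label{lem:packet}
Let $|A|,|A^{-1}|\le e^G$. Let $w$ be a smooth divergence-free field on $\RR^d$, and let $\ell\in\Pi$ with $|\ell|\le2$. Then
\[
\Big|\int\ell\cdot A^{-1}w(Ay)\,\p_1^2\Theta_s(y)\,dy\Big|\lesssim\Big(P_A(s)+\frac{e^{8G}}R\Big)\fint_{B_R}|(\nabla w)(Ay)|\,dy .
\]
\end{lemma}

\begin{proof}
Let $\mathcal N$ be the average on the right, and put $\mathcal E=e^{2G}\mathcal N/R$ and $\zeta=e_1+se_2$. The field $z(y)=A^{-1}w(Ay)$ is divergence-free, and $\nabla z=A^{-1}(\nabla w)(Ay)A$. Define
\[
T=\int\nabla z\,\Theta_s\,dy,\qquad\alpha=Te_1\in\mathbb C^d .
\]
On $B_R$ we have $\nabla\Theta_s=-2\pi i\zeta\Theta_s+O(R^{-d-1})$. One integration by parts shows that the integral in the statement equals $2\pi i\,\ell\cdot\alpha+O(\mathcal E)$.

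The identities $\int\p_lz\,\p_1\Theta_s=\int\p_1z\,\p_l\Theta_s$ give $T=\alpha\otimes\zeta+O(\mathcal E)$. We also know that $\operatorname{tr}T=0$ and $|ATA^{-1}|\lesssim\mathcal N$. Therefore
\[
|\alpha\cdot\zeta|\lesssim\mathcal E,\qquad|A\alpha|\,|B\zeta|\lesssim\mathcal N+e^{2G}\mathcal E .
\]
Write $\ell=\ell_0+t\zeta$ with $B\ell_0\perp B\zeta$. Then $|t|\le2e^{2G}$. Since $\ell$ and $\zeta$ lie in $\Pi$,
\[
|B\ell_0|=\frac{|B\ell\wedge B\zeta|}{|B\zeta|}\lesssim P_A(s)\,|B\zeta| .
\]
Using $\ell_0\cdot\alpha=B\ell_0\cdot A\alpha$, we obtain
\[
|\ell\cdot\alpha|\lesssim P_A(s)(\mathcal N+e^{2G}\mathcal E)+e^{2G}\mathcal E .
\]
As $P_A(s)\le e^{4G}$, the lemma follows.
\end{proof}

\subsection{A short path misses most directions}

\begin{lemma}\label{lem:few}
Let $m\ge2000$. Let $\dot A_t=\Gamma(t)A_t$, $A_0=\Id$, where $\int_0^1|\Gamma|\,dt\le G\le m/2000$. For every integrable $\mathcal N\ge0$ on $[0,1]$ there is $j\in\{1,\dots,m\}$ such that
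\[
\int_0^1P_{A_t}(s_j)\,\mathcal N(t)\,dt\le12\int_0^1\mathcal N(t)\,dt .
\]
\end{lemma}

\begin{proof}
Write $P_t=P_{A_t}$. The points $s_j$ have spacing $1/m$. So \eqref{eq:poisson} gives, for every $t$,
\begin{equation}\label{eq:sumP}
\sum_{j=1}^m\min\{P_t(s_j),m\}\le2m+m\int_\RR P_t\,ds\le6m .
\end{equation}
The matrix $B_t=A_t^{-T}$ solves $\dot B=-\Gamma^TB$. Hence $|\p_t\log P_t(s)|\le4|\Gamma(t)|$ for every $s$.

Divide $[0,1]$ into at most $G+1$ intervals, on each of which $\int|\Gamma|\le1$. Call $j$ \emph{bad} if $P_t(s_j)>m$ for some $t$. In that case $P_{t'}(s_j)>e^{-4}m$ at the left endpoint $t'$ of one of the intervals. By \eqref{eq:sumP}, each endpoint accounts for at most $6e^4$ indices. So the number of bad indices is at most $6e^4(G+1)\le m/2$.

By \eqref{eq:sumP} again, the average of $P_t(s_j)$ over the remaining indices is at most $12$ for every $t$. Multiply by $\mathcal N(t)$ and integrate.
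\end{proof}

\section{Proof of Proposition \ref{prop:lower}: choosing a scale and a base point}\label{sec:scale}

\subsection{The parameters}

Put
\[
G=c_1\min\{m,b\},\qquad a=b\,n^{-1/2},
\]
where $c_1=c_1(d)\le1/2000$ is a small constant. We use a large radius $R$, a small number $\ep\le1/R$ and a small number $\delta\in(0,1)$, and we put $\Lambda=2Re^G+1$. At the end we will fix $c_1$, $R$, $\ep$, $\delta$ and $N$, in this order.

The notation $O_*(\cdot)$ allows constants that depend on $d,m,b,M,R,\delta$. They do not depend on $n,\mu,p,u,\rho_0$ or the scales. Throughout, $n$ is large in terms of $d,m,b,M,R,\delta$.

We argue by contradiction and assume that
\begin{equation}\label{eq:contra}
U:=K_p\,\CC_p(u)\le\mu G/6 .
\end{equation}
This will prove the proposition with $c_0=c_1/6$.

\subsection{A quiet scale}

The intervals $[r_k/n,nr_k]$ have disjoint interiors. Apply Lemma \ref{lem:square} to $\nabla u(t)$ and integrate in time. We find an index $k$ such that, with $r=r_k\le n^{-2}$,
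\[
u^\circ:=u_{r/n}-u_{nr}\qquad\text{satisfies}\qquad\|\nabla u^\circ\|_{L^1_{t,x}}\le Un^{-1/2}.
\]
Write $u=u^\flat+u^\circ+u^\sharp$, where $u^\flat=u_{nr}$ and $u^\sharp=u-u_{r/n}$. The standard mollifier bounds give
\[
r\|\nabla^2u^\flat\|_{L^1_{t,x}}+r^{-1}\|u^\sharp\|_{L^1_{t,x}}\lesssim Un^{-1}.
\]
Now mollify at scale $\delta r$, and set
\[
v=u_{\delta r}=w+v^*,\qquad w=(u^\circ)_{\delta r},\qquad v^*=(u^\flat+u^\sharp)_{\delta r}.
\]
These fields are divergence-free and smooth in space. Since $\eta$ is even, mollification changes $u^\flat$ only at second order. Therefore
\begin{equation}\label{eq:uv}
r^{-1}\|u-v\|_{L^1_{t,x}}\lesssim U(\delta n^{-1/2}+n^{-1}).
\end{equation}
Putting derivatives on the mollifier, we also have, for every $t$ and every point $z$,
\begin{equation}\label{eq:sup}
\begin{aligned}
r\sup_{B(z,\Lambda r)}|\nabla^2w|&\le C_{\delta,\Lambda}\fint_{B(z,(\Lambda+1)r)}|\nabla u^\circ|,\\
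r\sup_{B(z,\Lambda r)}|\nabla^2v^*|&\le C_{\delta,\Lambda}\fint_{B(z,(\Lambda+1)r)}\big(r|\nabla^2u^\flat|+r^{-1}|u^\sharp|\big).
\end{aligned}
\end{equation}

\subsection{A good base point}

Let $Y_t$ be the flow of $v$. It consists of smooth volume-preserving diffeomorphisms.

\begin{lemma}\label{lem:point}
There is $x_0\in E_k$ with the following properties. Put $\gamma(t)=Y_t(x_0)$ and
\[
h_f(t)=r\sup_{B(\gamma(t),\Lambda r)}|\nabla^2f(t,\cdot)| .
\]
Then
\begin{gather}
\int_0^1|\nabla v(t,\gamma(t))|\,dt\le G,\label{eq:I1}\\
\int_0^1\fint_{B_R}|\nabla w(t,Y_t(x_0+ry))|\,dy\,dt\le Gn^{-1/2},\label{eq:I2}\\
\frac1r\int_0^1\fint_{B_{2R}}|u-v|(t,Y_t(x_0+ry))\,dy\,dt\lesssim G(\delta n^{-1/2}+n^{-1}),\label{eq:I3}\\
\int_0^1h_w\,dt=O_*(n^{-1/2}),\qquad\int_0^1h_{v^*}\,dt=O_*(n^{-1}).\label{eq:I4}
\end{gather}
\end{lemma}

\begin{proof}
Regard the five left sides as functions of $x_0\in\TT^d$. Translations and the maps $Y_t$ preserve measure. By \eqref{eq:uv} and \eqref{eq:sup}, the means of these functions are at most
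\[
U,\qquad Un^{-1/2},\qquad CU(\delta n^{-1/2}+n^{-1}),\qquad C_{\delta,\Lambda}Un^{-1/2},\qquad C_{\delta,\Lambda}Un^{-1}.
\]
Each function exceeds $6/\mu$ times its mean on a set of measure at most $\mu/6$. Since $|E_k|\ge\mu$, some point of $E_k$ avoids all five sets. Now use $6U/\mu\le G$.
\end{proof}

\section{Proof of Proposition \ref{prop:lower}: linearization}\label{sec:lin}

\subsection{The mollified flow near the base point}

Put
\[
\Gamma(t)=\nabla v(t,\gamma(t)),\qquad A_t=DY_t(x_0).
\]
Then $\dot A_t=\Gamma A_t$, and \eqref{eq:I1} gives $|A_t|,|A_t^{-1}|\le e^G$. Lifting to $\RR^d$, define
\[
Z_t(y)=\frac{Y_t(x_0+ry)-\gamma(t)}r,\qquad\mathcal R(t,z)=\frac{v(t,\gamma(t)+rz)-v(t,\gamma(t))}r-\Gamma(t)z .
\]
By Taylor's formula and \eqref{eq:I4},
\begin{equation}\label{eq:Rsmall}
\int_0^1\|\mathcal R(t,\cdot)\|_{C^1(B_\Lambda)}\,dt=O_*(n^{-1/2}).
\end{equation}

\begin{lemma}\label{lem:Z}
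For $y\in B_{2R}$ and $0\le t\le1$, the points $Z_t(y)$ and $A_ty$ lie in $B_\Lambda$, and
\begin{gather}
Z_t(y)=A_ty+O_*(n^{-1/2}),\qquad|DZ_t(y)|,\,|DZ_t(y)^{-1}|\le2e^G,\label{eq:Z1}\\
Z_1(y)=A_1\Big(y+\int_0^1A_t^{-1}\mathcal R(t,A_ty)\,dt\Big)+O_*(n^{-1}).\label{eq:Z2}
\end{gather}
\end{lemma}

\begin{proof}
We have $\dot Z=\Gamma Z+\mathcal R(t,Z)$, and so
\[
Z_t(y)=A_t\Big(y+\int_0^tA_{t'}^{-1}\mathcal R(t',Z_{t'}(y))\,dt'\Big).
\]
By \eqref{eq:Rsmall}, the first bound in \eqref{eq:Z1} holds as long as $Z_t(y)$ stays in $B_\Lambda$. Since $|A_ty|\le\Lambda-1$, it stays there up to time one when $n$ is large. The bounds on $DZ_t$ follow from Gr\"onwall's inequality, \eqref{eq:I1} and \eqref{eq:Rsmall}. Finally, replacing $Z_t(y)$ by $A_ty$ inside $\mathcal R$ costs $O_*(n^{-1})$, by \eqref{eq:Rsmall} and \eqref{eq:Z1}.
\end{proof}

\subsection{Comparison with the true flow}

For $y\in B_R$, put
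\[
f_0(y)=r^{-1}\rho_0(x_0+ry),\qquad f_1(y)=r^{-1}\rho_1(Y_1(x_0+ry)).
\]

\begin{lemma}\label{lem:compare}
We have
\[
\fint_{B_R}|f_0-f_1|\,dy\lesssim(1+M)Re^{2G}G\,(\delta n^{-1/2}+n^{-1}).
\]
\end{lemma}

\begin{proof}
The maps $W_t=Y_t^{-1}\circ X_t$ preserve measure. For almost every $x$, the curve $W_t(x)$ is absolutely continuous, and
\[
\dot W_t=DY_t(W_t)^{-1}(u-v)(t,Y_t(W_t)).
\]
For $x=x_0+ry$ with $y\in B_R$, let $\Delta(y)=\min\{r^{-1}|W_1(x)-x|,\,1\}$. Until $W_t(x)$ reaches distance $r$ from $x$, it lies in $B(x_0,2Rr)$, where \eqref{eq:Z1} applies. Thus
\[
\Delta(y)\le\frac{2e^G}r\int_0^1\Big(\mathbf 1_{B(x_0,2Rr)}\,|u-v|(t,Y_t(\cdot))\Big)(W_t(x))\,dt .
\]
Integrating in $x$ and using \eqref{eq:I3}, we get
\begin{equation}\label{eq:Delta}
\fint_{B_R}\Delta\,dy\lesssim e^GG(\delta n^{-1/2}+n^{-1}).
\end{equation}

We have $\rho_0=\rho_1\circ Y_1\circ W_1$ almost everywhere. Hence $|f_0-f_1|\lesssim Me^G\Delta$ almost everywhere on $\{\Delta<1\}$. For large $n$, this set has positive measure by \eqref{eq:Delta}. The oscillation of $f_0$ on $B_R$ is $O(R)$ by \eqref{eq:corr}, and that of $f_1$ is $O(Me^GR)$ by \eqref{eq:Z1}. So $|f_0-f_1|\lesssim(1+M)Re^G$ on all of $B_R$. Together, these bounds give
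\[
|f_0-f_1|\lesssim(1+M)Re^G\Delta\qquad\text{almost everywhere in }B_R .
\]
The lemma follows from \eqref{eq:Delta}.
\end{proof}

\subsection{The linearized identity}

Let $\ell,a_j,\vartheta_j$ describe the corrugation of $\rho_0$ at $(x_0,r)$. Define
\[
\tilde w(t,z)=r^{-1}w(t,\gamma(t)+rz),\qquad S(y)=\sum_{j=1}^ma_j\cos(2\pi\zeta_j\cdot y+\vartheta_j).
\]

\begin{lemma}\label{lem:identity}
There is an affine function $\mathcal A$ such that
\[
\fint_{B_R}\Big|S(y)-\int_0^1\ell\cdot A_t^{-1}\tilde w(t,A_ty)\,dt-\mathcal A(y)\Big|\,dy\le\ep a+C(1+M)Re^{2G}G\,\delta n^{-1/2}+O_*(n^{-1}).
\]
\end{lemma}

\begin{proof}
Expand $\rho_1$ about $\gamma(1)$. The second-order term contributes $O_*(r)=O_*(n^{-1})$ to $f_1$. Put $\ell'=A_1^T\nabla\rho_1(\gamma(1))$. By \eqref{eq:Z2}, there is a constant $c'$ such that
\begin{equation}\label{eq:f1}
f_1(y)=c'+\ell'\cdot y+\int_0^1\ell'\cdot A_t^{-1}\mathcal R(t,A_ty)\,dt+O_*(n^{-1}).
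\end{equation}
In particular, $f_1=c'+\ell'\cdot y+O_*(n^{-1/2})$ on $B_R$. By \eqref{eq:corr}, we also have $f_0=c+\ell\cdot y+O_*(n^{-1/2})$ there. Lemma \ref{lem:compare} then gives $\ell'=\ell+O_*(n^{-1/2})$. So we may replace $\ell'$ by $\ell$ in the integral in \eqref{eq:f1}, with error $O_*(n^{-1})$.

Next, $v=w+v^*$. On $B_\Lambda$, the difference $\mathcal R(t,\cdot)-\tilde w(t,\cdot)$ is therefore an affine function plus $O(\Lambda^2h_{v^*}(t))$. By \eqref{eq:I4}, this error integrates to $O_*(n^{-1})$. It remains to combine \eqref{eq:f1}, \eqref{eq:corr} and Lemma \ref{lem:compare}.
\end{proof}

\subsection{Conclusion of the proof of Proposition \ref{prop:lower}}

Put
\[
\mathcal N(t)=\fint_{B_R}|(\nabla\tilde w)(t,A_ty)|\,dy .
\]
By \eqref{eq:Z1}, replacing $A_ty$ by $Z_t(y)$ changes $\mathcal N(t)$ by $h_w(t)\,O_*(n^{-1/2})$. So \eqref{eq:I2} and \eqref{eq:I4} give
\begin{equation}\label{eq:N}
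\int_0^1\mathcal N\,dt\le Gn^{-1/2}+O_*(n^{-1}).
\end{equation}
Let $j$ be the index given by Lemma \ref{lem:few} for the path $A_t$ and this function $\mathcal N$.

Every $\zeta_l$ has first component one. Two integrations by parts give
\[
\int S\,\p_1^2\Theta_{s_j}\,dy=-2\pi^2\sum_{l=1}^ma_l\Big(e^{i\vartheta_l}\hat\eta\big(R(\zeta_j-\zeta_l)\big)+e^{-i\vartheta_l}\hat\eta\big(R(\zeta_j+\zeta_l)\big)\Big).
\]
Here $\hat\eta(0)=1$ and $|\hat\eta(\xi)|\lesssim|\xi|^{-1}$. Also $|\zeta_j-\zeta_l|\ge1/m$ for $l\ne j$, and $|\zeta_j+\zeta_l|\ge2$. So the modulus of this integral is at least $a$, provided $R\ge Cm^2$.

Fix $R\ge\max\{Cm^2,e^{8G}\}$, and test Lemma \ref{lem:identity} against $\p_1^2\Theta_{s_j}$. The affine function drops out. Lemmas \ref{lem:packet} and \ref{lem:few} bound the contribution of $\tilde w$ by $C\int_0^1\mathcal N\,dt$. Using \eqref{eq:N} and multiplying by $\sqrt n$, we obtain
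\[
b\le C_1G+C_1\ep b+C_1(1+M)Re^{2G}G\,\delta+O_*(n^{-1/2}),
\]
where $C_1$ depends only on $d$.

Take $c_1\le1/(5C_1)$, so that the first term is at most $b/5$. This fixes $G$ and $R$. Then choose $\ep$, $\delta$ and $N$ so that each of the other three terms is at most $b/5$. We obtain $b\le4b/5$, so \eqref{eq:contra} is impossible. \qed

\section{Proof of Proposition \ref{prop:build}: the random walk}\label{sec:walk}

In this section the fast variables are treated as independent. Section \ref{section:dummy}\label{section:dummy} is purely planar, apart from a cutoff in $x$. Put $a=m/\sqrt n$, and assume that $n$ is large in terms of $m$.

Let $\Omega=\RR^2/m\ZZ^2$, with its uniform probability measure. For $H\in C^\infty(\Omega)$, let $\Sigma_H^\sigma$ be the time-$\sigma$ flow of $\nabla^\perp H$ on $\RR^2$. The map $\Sigma_H^\sigma-\id$ is periodic. Hence $D\Sigma_H^\sigma$ is a function on $\Omega$, with values in $SL_2$ and with mean $\Id$.

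\subsection{Diffusion steps}

Define
\[
H_\circ(\omega)=\frac1{2\pi}\sum_{j=1}^m\sin(2\pi\zeta_j\cdot\omega).
\]
For $0\le\sigma\le2a$, Taylor expansion in $\sigma$ and the orthogonality of the $m$ modes give
\begin{gather}
\Sigma_{H_\circ}^\sigma(\omega)=\omega+\sigma\sum_{j=1}^m\zeta_j^\perp\cos(2\pi\zeta_j\cdot\omega)+O_m(a^2)\quad\text{in }C^1,\label{eq:expand}\\
\fint_\Omega|D\Sigma_{H_\circ}^\sigma-\Id|^2\,d\omega\lesssim ma^2=m^3/n .\label{eq:var}
\end{gather}
Let $\chi$ be a smooth function on matrices, with values in $[0,1]$, that equals $1$ when $|F-\Id|\le\frac1{10}$ and $0$ when $|F-\Id|\ge\frac15$. Starting from $\bar F_0=\Id$, with independent $\omega_i\in\Omega$, define
\[
\bar\sigma_i=2a\,\chi(\bar F_{i-1}),\qquad\bar F_i=\bar F_{i-1}\,D\Sigma_{H_\circ}^{\bar\sigma_i}(\omega_i).
\]
Each step changes the matrix by $O_m(a)$, so $|\bar F_i-\Id|\le\frac14$ for all $i$. The sequence $\bar F_i$ is a martingale. By \eqref{eq:var}, $\mathbb E|\bar F_i-\Id|^2\lesssim im^3/n$.

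We run $n_1=\lfloor c_2n/m^3\rfloor$ such steps, where $c_2>0$ is a small absolute constant. By Chebyshev's inequality,
\begin{equation}\label{eq:active}
\mathbb P\big(|\bar F_i-\Id|<\tfrac1{10}\big)\ge\tfrac34\qquad\text{for }0\le i\le n_1 .
\end{equation}

\subsection{Return steps}

Let
\[
J_+(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad J_-(t)=\begin{pmatrix}1&0\\t&1\end{pmatrix}.
\]
If $F\in SL_2$ and $|F-\Id|\le\frac14$, then
\begin{equation}\label{eq:reset}
F\,J_+(t_1)J_-(t_2)J_+(t_3)J_-(t_4)=\Id
\end{equation}
with bounded smooth functions $t_l(F)$. Indeed, put $q=F_{11}+F_{12}\ge\frac12$, and take $t_1=1$, $t_2=(1-F_{11})/q$ and $t_3=-q$. The first row is then $(1,0)$. Since the determinant is one, $t_4$ can be chosen to clear the remaining entry.

A \emph{round} consists of $n_1$ diffusion steps followed by the four return steps \eqref{eq:reset}. We concatenate
\[
\nu=\lceil n/n_1\rceil\lesssim m^3
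\]
rounds, and we number all the steps $1,\dots,T$. This defines \emph{nominal} amplitudes $\bar\sigma_i$, equal to the appropriate $t_l$ at a return step, and nominal matrices $\bar F_i$. Each $\bar\sigma_i$ is a smooth function of $\omega_1,\dots,\omega_{i-1}$. All the $\bar F_i$ are bounded by an absolute constant, and each round starts from $\Id$.

A constant shear is not periodic, so we realize the return steps with a sawtooth. Let $I\subset\RR/\ZZ$ be an interval of length $1/(32\nu)$. Choose a smooth $1$-periodic function $h$ with
\[
h''=1\quad\text{outside }I,\qquad|h''|\lesssim\nu .
\]
For $\omega=(\omega^{(1)},\omega^{(2)})$, put $H_+=-h(\omega^{(2)})$ and $H_-=h(\omega^{(1)})$. Let $\omega^*$ denote the coordinate on which $H_\pm$ depends. Then
\[
D\Sigma_{H_\pm}^\sigma(\omega)=J_\pm\big(\sigma h''(\omega^*)\big).
\]
This is the nominal shear $J_\pm(\sigma)$ whenever $\omega^*\notin I$. We write $H_i\in\{H_\circ,H_+,H_-\}$ for the Hamiltonian of step $i$.

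\subsection{Stopping after a failed return}

Choose smooth cutoffs $\theta_1,\dots,\theta_T$ on $\RR^d$ and $\tau_1,\dots,\tau_T$ on $\RR/\ZZ$, with values in $[0,1]$, such that:
\begin{itemize}
\item $\theta_i$ is supported in $\frac34Q$ and equals $1$ on $\frac12Q$;
\item $\tau_i$ vanishes on $I$ and equals $1$ outside the doubled interval $2I$;
\item $\theta_i=1$ on the support of $\theta_{i+1}$, and $\tau_i=1$ on the support of $\tau_{i+1}$.
\end{itemize}
Define
\[
\chi_i=\theta_i(x)\prod_{\substack{l<i\\ l\text{ a return step}}}\tau_i(\omega_l^*),\qquad\sigma_i=\chi_i\bar\sigma_i,
\]
and define the actual walk by
\begin{equation}\label{eq:walk}
F_0=\Id,\qquad F_i=F_{i-1}\,D\Sigma_{H_i}^{\sigma_i}(\omega_i).
\end{equation}
Each $\sigma_i$ is a smooth function of $(x,\omega_1,\dots,\omega_{i-1})$.

\begin{lemma}\label{lem:walk}
The walk \eqref{eq:walk} has the following properties.
\begin{enumerate}
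\item $|F_i|=|F_i^{-1}|\lesssim m^3$ for all $i$, all $x$ and all $\omega\in\Omega^T$.
\item There are at least $n$ diffusion steps. For each such step $i$ there is an open set $\mathcal O_i\subset\Omega^T$, of measure at least $\frac12$, such that
\[
\sigma_i=2a\quad\text{and}\quad|F_{i-1}-\Id|<\tfrac1{10}\qquad\text{for }x\in\tfrac12Q,\ \omega\in\mathcal O_i .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\chi_i\ne0$. The cutoffs are nested, so $\chi_l=1$ for all $l<i$. Also $\omega_l^*\notin I$ at every earlier return step. Hence $F_{i-1}=\bar F_{i-1}$, and
\[
|F_i|\lesssim|D\Sigma_{H_i}^{\sigma_i}|\lesssim\nu .
\]
If instead $\chi_i=0$, then $F_i=F_{i-1}$. This proves (1).

For (2), let $\mathcal O_i$ be the set where $|\bar F_{i-1}-\Id|<\frac1{10}$ and $\omega_l^*\notin\overline{2I}$ at all $4\nu$ return steps. By \eqref{eq:active}, its measure is at least $\frac34-4\nu\cdot2|I|=\frac12$. For $x\in\frac12Q$ and $\omega\in\mathcal O_i$ we have $\chi_i=1$. Therefore $F_{i-1}=\bar F_{i-1}$ and $\sigma_i=2a$.
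\end{proof}

\section{Proof of Proposition \ref{prop:build}: realizing the walk}\label{sec:real}

\subsection{Defining the diffeomorphism}

We choose lengths $\lambda_1>\dots>\lambda_T$ successively, each sufficiently small in terms of the previous ones and of all the other data. Put
\[
\omega(x)=(x'/\lambda_1,\dots,x'/\lambda_T)\in\Omega^T .
\]
Let $\sigma_i(x)$ and $F_i(x)$ denote the functions of Section \ref{sec:walk} evaluated at $(x,\omega(x))$. Note that $\sigma_i(x)$ involves only $\lambda_1,\dots,\lambda_{i-1}$.

Let $S_i$ be the time-one map of the divergence-free field
\[
\nabla^\perp\big(\lambda_i^2\,\sigma_i(x)\,H_i(x'/\lambda_i)\big),
\]
which is supported in $\frac34Q$. Set
\[
\phi_0=\id,\qquad\phi_i=\phi_{i-1}\circ S_i,\qquad\phi=\phi_T\in\mathcal D .
\]
In this section, the constants in $O(\lambda_i)$ and $O(\lambda_i^2)$ may depend on all the data and on $\lambda_1,\dots,\lambda_{i-1}$. They do not depend on $\lambda_i$ or $x$.

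Fix $x$ and use the variable $y$ in $x+\lambda_iy$. On bounded sets, the rescaled field is within $O(\lambda_i)$ in $C^1$ of the field $\sigma_i(x)(\nabla^\perp H_i)(x'/\lambda_i+y')$. By the continuous dependence of flows on the field,
\begin{equation}\label{eq:S}
\frac{S_i(x+\lambda_iy)-x}{\lambda_i}=\Xi_i(y)+O(\lambda_i),\qquad\Xi_i(y):=\Big(\Sigma_{H_i}^{\sigma_i(x)}\Big(\frac{x'}{\lambda_i}+y'\Big)-\frac{x'}{\lambda_i},\ y''\Big).
\end{equation}
This holds in $C^1(B_{1/\ep})$, uniformly in $x$.

\subsection{Estimates for the distortion}

Taking $y=0$ in \eqref{eq:S} and using the chain rule, we get
\begin{align*}
\phi_i(x)&=\phi_{i-1}(x)+O(\lambda_i),\\
D\phi_i(x)&=D\phi_{i-1}(x)\Big(D\Sigma_{H_i}^{\sigma_i(x)}(x'/\lambda_i)\oplus\Id\Big)+O(\lambda_i).
\end{align*}
The second relation is the recursion \eqref{eq:walk} up to an error $O(\lambda_i)$. The number of steps and the bounds on the factors do not depend on the lengths. So, for any prescribed $\kappa'>0$, we can arrange that for all $i$
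\begin{equation}\label{eq:close}
\|D\phi_i-F_i\oplus\Id\|_\infty\le\kappa',\qquad\|\phi-\phi_i\|_\infty\le\kappa'\lambda_i,\qquad\|\phi-\id\|_\infty\le\kappa .
\end{equation}
If $\kappa'$ is small in terms of $m$, then Lemma \ref{lem:walk}(1) gives $\|D\phi\|_\infty+\|D\phi^{-1}\|_\infty\lesssim m^3$.

\subsection{Equidistribution}

Let $x$ be uniformly distributed in $\frac12Q$. When $\lambda_1$ and all the ratios $\lambda_{i+1}/\lambda_i$ tend to zero, the law of $\omega(x)$ converges weakly to the uniform measure on $\Omega^T$. Indeed, every nontrivial character of $\Omega^T$ becomes a plane wave in $x$ whose frequency tends to infinity.

The sets $\mathcal O_i$ are open and finite in number. So we can arrange that, for every diffusion step $i$,
\[
\tilde E_i:=\{x\in\tfrac12Q:\ \omega(x)\in\mathcal O_i\}\qquad\text{satisfies}\qquad|\tilde E_i|\ge\tfrac14\big|\tfrac12Q\big|=2^{-d-2}|Q| .
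\]
We also require that $\lambda_1\le n^{-2}$, that $\lambda_{i+1}\le n^{-2}\lambda_i$, and that $B(x,\lambda_1/\ep)\subset Q$ for $x\in\frac12Q$.

\subsection{Conclusion of the proof of Proposition \ref{prop:build}}

Let $i$ be a diffusion step and let $x\in\tilde E_i$. Let $\ell\in\Pi$ be the first row of $F_{i-1}(x)$. By Lemma \ref{lem:walk}(2), we have $|\ell-e_1|<\frac1{10}$ and $\sigma_i(x)=2a$.

Let $|y|\le1/\ep$. By \eqref{eq:S} and Taylor's formula,
\[
\phi_i(x+\lambda_iy)=\phi_{i-1}(x)+\lambda_iD\phi_{i-1}(x)\,\Xi_i(y)+O(\lambda_i^2).
\]
Take the first component, and use \eqref{eq:close} and \eqref{eq:expand}. With $c=\phi_{i-1}^1(x)/\lambda_i$, we obtain
\[
\frac{\phi^1(x+\lambda_iy)}{\lambda_i}=c+\ell\cdot y+\sum_{j=1}^m2a\,(\ell\cdot\zeta_j^\perp)\cos\Big(2\pi\zeta_j\cdot\Big(y+\frac x{\lambda_i}\Big)\Big)+O_m(a^2)+O(\kappa'/\ep)+O(\lambda_i).
\]
The constant in $O(\kappa'/\ep)$ depends only on $d$. The first error is at most $\ep a/3$ if $n\ge N'(m,\ep)$. Each of the other two is at most $\ep a/3$ once $\kappa'$ and the lengths are small.

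Finally, $\ell\cdot\zeta_j^\perp=\ell_2-s_j\ell_1$ has modulus between $0.8$ and $2.3$. After shifting the phases, the amplitudes therefore lie in $[a,5a]$. So $\phi^1$ has an $(m,a,\ep)$-corrugation at $(x,\lambda_i)$. Let $r_k$ and $E_k$ be the lengths $\lambda_i$ and the sets $\tilde E_i$ of the first $n$ diffusion steps. Then Definition \ref{def:corr} is satisfied with $b=m$ and $\mu=2^{-d-2}|Q|$. \qed

\end{document}
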